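\documentclass[a4paper, 12pt, notitlepage]{amsart}
\usepackage[colorlinks]{hyperref}
\usepackage{amssymb, amsfonts, amsthm, amsmath, mathrsfs}

\newcommand{\supp}{\operatorname{supp}}
\newcommand{\mix}{\operatorname{mix}}
\newcommand{\TV}{\operatorname{TV}}
\newcommand{\sd}{\operatorname{sd}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\zed}{\mathbb{Z}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bU}{\mathbb{U}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Var}{\mathbf{Var}}
\newcommand{\Prob}{\mathbf{Prob}}
\newcommand{\sC}{\mathscr{C}}
\newcommand{\sE}{\mathscr{E}}
\newcommand{\sG}{\mathscr{G}}
\newcommand{\sK}{\mathscr{K}}
\newcommand{\sX}{\mathscr{X}}
\newcommand{\ip}[2]{\langle #1, #2\rangle}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\title[Cut-off for sandpiles]{Cut-off for the abelian sandpile model on all regular graphs of degree at least three}
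\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Cut-off for abelian sandpile dynamics has been known on particular graphs, such as complete graphs and periodic tilings, whose slowly decaying eigenfunctions can be written down. It is proved here that cut-off occurs on every growing sequence of connected simple regular graphs of degree at least 3, and more generally whenever the number of independent cycles is comparable to the maximum degree times the number of vertices. No symmetry, expansion or volume growth condition is imposed, and the degree may be unbounded. The main step concerns the spectrum: on every large graph of this kind, with $n$ vertices and maximum degree $D$, there are $n^{1-o(1)}$ dissociated characters whose eigenvalues lie within $(\log n)^{0.631}/(D^2n)$ of the unit circle.
\end{abstract}

\maketitle

\section{Introduction}

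In the abelian sandpile model \cite{BTW88}, \cite{D90}, chips are dropped one at a time on uniformly random vertices of a finite graph. A vertex holding at least as many chips as its degree sends one along each edge, and chips which reach a designated sink disappear. The stable configurations form a Markov chain. A basic question is whether this chain has the \emph{cut-off phenomenon} \cite{D96}, that is, whether it passes to equilibrium in a time interval which is short compared to its mixing time.

So far the question has been answered one family of graphs at a time. Jerison, Levine and Pike \cite{JLP19} described the eigenvalues on a general graph and proved cut-off on the complete graph. Hough, Jerison and Levine \cite{HJL19} treated the square torus. Hough and Son treated periodic tilings, with periodic boundary or with an open boundary along planes of symmetry \cite{HS21a}, and computed the constants which govern the mixing time in examples \cite{HS21b}. Slow mixing has also been proved on Sierpi\'nski gasket graphs \cite{KSW22} and on percolation clusters \cite{BCD23}. The problem of finding further classes of graphs with cut-off is raised in \cite{KSU26}.

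Recently Blachar, Hermon and Salez \cite{BHS26} proved that a continuous time random walk on an abelian group, with jump rates which are not too small, has cut-off exactly when the product of its spectral gap and mixing time diverges. With \cite{KSW22} this gives cut-off on the gasket. For sandpiles on a general graph, what remains is to prove that the product diverges. The known lower bounds for the mixing time rest on explicit harmonic modulo 1 functions of small norm, obtained from symmetry or from a small subgraph which is repeated many times. A general graph offers neither. This article constructs such functions on any graph with sufficiently many cycles, and deduces cut-off.

\subsection{Precise statement of results}
Let $G=(V,E)$ be a finite connected graph without loops, possibly with multiple edges, having $n$ vertices and sink $s$. Let $D$ be the largest degree of a vertex other than $s$. The \emph{cycle rank} of the underlying simple graph is
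\[
 \beta(G)=\#\{\text{pairs of adjacent vertices}\}-n+1.
\]
The only hypothesis made on $G$ is that, for a fixed $\kappa>0$,
\begin{equation}\label{hypothesis}
 \beta(G)\geq \kappa Dn.
\end{equation}

Write $\Delta f(x)=\sum_{(x,y)\in E}(f(x)-f(y))$, and let $\Delta'$ be $\Delta$ with the row and column of $s$ removed. The recurrent states form the group $\sG=\zed^{V\setminus\{s\}}/\Delta'\zed^{V\setminus\{s\}}$. The dynamics are the random walk on $\sG$ whose step distribution $\mu$ is the law of one chip at a uniform vertex of $V$, see \cite{JLP19}. With $\bU$ the uniform measure on $\sG$, the mixing time from any recurrent state is
\[
 t_{\mix}(\epsilon)=\min\left\{t:\|\mu^{*t}-\bU\|_{\TV}\leq\epsilon\right\}.
\]
A sequence of graphs has cut-off if $t_{\mix}(\epsilon)/t_{\mix}(1-\epsilon)\to1$ for each $0<\epsilon<\frac12$.

\begin{theorem}\label{cutoff_theorem}
Sandpile dynamics have cut-off along every sequence of graphs with $n\to\infty$ which satisfy \eqref{hypothesis} for a fixed $\kappa>0$. In particular, there is cut-off along every sequence of connected simple regular graphs of degree at least $3$ with $n \to \infty$.
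\end{theorem}

A simple regular graph of degree at least 3 satisfies \eqref{hypothesis} with $\kappa=\frac16$. The theorem also covers all simple graphs of bounded degree and minimum degree at least 3. It covers connected pieces of \emph{arbitrary shape} in an infinite graph of this kind, such as $\zed^d$ with $d\geq2$, given an open boundary. Indeed, if such a piece spans $k\geq n-2$ edges, then at most $2k/3$ of its vertices are not adjacent to the sink, so that $\beta(G)\geq k/3$.

Some condition on the cycles is needed. On a cycle the chain is exactly uniform after one step. On a triangle joined to the sink by a long path it is a slow walk on $\zed/3\zed$, which has no cut-off.

Theorem \ref{cutoff_theorem} is a consequence of the following quantitative estimates.

\begin{theorem}\label{mixing_theorem}
Fix $\kappa>0$, $0<\epsilon<\frac12$, and $\frac{\log2}{\log3}<\alpha<1$. If $G$ satisfies \eqref{hypothesis} and $n\geq n_0(\kappa,\epsilon,\alpha)$, then
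\begin{align*}
 t_{\mix}(1-\epsilon)&\geq D^2n(\log n)^{1-\alpha},\\
 t_{\mix}(\epsilon)-t_{\mix}(1-\epsilon)&\ll_\epsilon\sqrt{D^2n\,t_{\mix}(1-\epsilon)}.
\end{align*}
\end{theorem}

For simple graphs the mixing time is $O(D^2n\log n)$ by \cite{JLP19}, so it is now determined to within a factor $(\log n)^{0.631}$. The method does not locate the cut-off more precisely, and it is left open whether the order is always $D^2n\log n$.

The main work lies in a result on the spectrum. Put $e(t)=e^{2\pi it}$. The characters of $\sG$ are the maps $\sigma\mapsto e(\ip{\xi}{\sigma})$, where $\xi:V\to\bR$ vanishes at $s$ and is \emph{harmonic modulo 1}, meaning that its \emph{prevector} $\Delta\xi$ is integer valued. The corresponding eigenvalue is
\[
 \hat\mu(\xi)=\frac1n\sum_{x\in V}e(\xi(x)).
\]
A family of characters is \emph{dissociated} if no product of them with exponents in $\{0,\pm1\}$, not all zero, is trivial.

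\begin{theorem}\label{spectrum_theorem}
Fix $\kappa>0$ and $\alpha>\frac{\log2}{\log3}$. If $G$ satisfies \eqref{hypothesis} and $n\geq n_0(\kappa,\alpha)$, then $\sG$ has a dissociated family of at least $n\exp(-(\log\log n)^6)$ characters, each of which satisfies
\[
 |\hat\mu(\xi)|\geq1-\frac{(\log n)^\alpha}{D^2n}.
\]
\end{theorem}

In the other direction, each non-trivial character has $|\hat\mu(\xi)|\leq1-4/(D^2n)$, see Lemma \ref{gap_lemma}.

\subsection{Discussion of method}
Theorem \ref{spectrum_theorem} asks for many integer vectors $\nu$ whose potential $\Delta^{-1}\nu$ has small $\ell^2$ norm. The difficulty is seen on a long strip with irregular edges. Across the support of a vector $\nu$ of sum zero, the potential jumps by a real number, the moment of $\nu$, and there is no reason for the moments of nearby dipoles to satisfy an integer relation.

A moment of size $v^{-1/2}$ is harmless out to distance $v$. If an interval of length $v$ contains about $v$ vectors with moments of this size, then they can be paired so that the moments agree to within $v^{-3/2}$. The differences are harmless out to distance $v^3$, and their squared norm has only doubled. Iteration gives the exponent $\log2/\log3$. Repeated differencing of this type is familiar from the algorithms of Karmarkar and Karp \cite{KK82} and of Blum, Kalai and Wasserman \cite{BKW03}.

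On an arbitrary graph there might appear to be many moments to cancel, and even two would remove the gain. The central point of the proof is that there is effectively only one. The long range part of $\|\Delta^{-1}\nu\|_2^2$ is written as the variance of $\ip{\nu}{\phi}$, where $\phi$ is a Gaussian field with small Laplacian. Such a field is nearly constant near its maximum. Since a suitable perturbation of it has a maximum in a prescribed set of bounded volume, the field is nearly constant near a typical vertex with a definite probability. This limits the number of directions in which it fluctuates, and forces the vectors $\nu$ into few clusters. The use of a maximum is in the spirit of the Alexandrov--Bakelman--Pucci estimate, and the conclusion may be compared with Hino's bound for the martingale dimension of a fractal \cite{H13}. Scales are measured by volume, and averages over balls are replaced by the divisible sandpile of Levine and Peres \cite{LP09}, so that no regularity of $G$ is needed.

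The passage from Theorem \ref{spectrum_theorem} to cut-off, in Section \ref{cutoff_section}, follows the varentropy method of Salez \cite{S24}, \cite{S25} in the form given in \cite{BHS26}. The only change is an adaptation to discrete time. Proofs are included.

\section{Green's functions and the divisible sandpile}\label{green_section}

Throughout, $G$ satisfies \eqref{hypothesis} and $L=\Delta/D$. Norms and inner products on $V$ use counting measure, and $\one_x$ is the point mass at $x$. Three elementary facts are used repeatedly.
\begin{enumerate}
\item[(a)] The function $Lf$ has sum zero, so $\|Lf\|_1=2\sum(Lf)^+=2\sum(Lf)^-$. Its sum over a set $\{f>a\}$ or $\{f\geq a\}$ is non-negative.
\item[(b)] If $f(x)\leq f'(x)$ then $L\min(f,f')(x)\geq Lf(x)$. Hence, for a constant $a$, $\|L\min(f,a)\|_1\leq\|Lf\|_1$.
\item[(c)] If $Lf\leq0$ outside a non-empty set $B$, then $f$ attains its maximum in $B$.
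\end{enumerate}

For $\Omega\subsetneq V$ let $g_\Omega(x,y)$ be the Green's function of $L$ with zero values outside $\Omega$. It is symmetric, and $0\leq g_\Omega(x,y)\leq g_\Omega(y,y)$. The mean exit time $\tau_\Omega(y)=\sum_xg_\Omega(x,y)$ satisfies $L\tau_\Omega=1$ on $\Omega$ and $L\tau_\Omega\leq0$ elsewhere. Define the \emph{time scale of volume $v$} by
\[
 T_v(y)=\max_{|\Omega|\leq v}\tau_\Omega(y)\quad(1\leq v<n),\qquad T_v(y)=\infty\quad(v\geq n).
\]

The resolvent $Q_t=(I+tL)^{-1}$ is symmetric, stochastic and positive definite. A \emph{kernel of duration $t$} is a product $R=Q_{t_1}\cdots Q_{t_j}$ with $t_1+\cdots+t_j\leq t$. It is doubly stochastic, and the identity $Q_tf-f=-tQ_tLf$ gives
\begin{equation}\label{kernel_bounds}
 \|Rf-f\|_1\leq t\|Lf\|_1,\qquad R\psi\leq\psi+t\quad\text{if }L\psi\geq-1.
\end{equation}

The first lemma is the least action description of the divisible sandpile, with initial mass $\sigma$, capacity $c$ and killing rate $\omega$.

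\begin{lemma}\label{odometer_lemma}
Let $\sigma,c,\omega$ be non-negative functions on $V$ with $\sum\sigma\leq\sum c$. There is a least function $u\geq0$ for which $\sigma'=\sigma-(L+\omega)u$ satisfies $\sigma'\leq c$. For this function, $\sigma'\geq0$, $\sum\sigma'\leq\sum\sigma$, and $\sigma'=c$ on $\supp u$.
\end{lemma}

\begin{proof}
Choose $c'\leq c$ with the same sum as $\sigma$, solve $Lu=\sigma-c'$, and add a constant to make $u\geq0$. Thus the constraints can be met. The set of solutions is closed, and by (b) is closed under minima, so it has a least element. If $u(x)>0$ and $\sigma'(x)<c(x)$, then $u(x)$ could be lowered. If $u(x)=0$ then $\sigma'(x)\geq\sigma(x)\geq0$. Finally, $\sum\sigma'=\sum\sigma-\sum\omega u$.
\end{proof}

Call $u$ the \emph{odometer}. Unless it is specified, $\omega=0$. For $1\leq v\leq n$ let $u^\omega_{x,v}$ be the odometer for $\sigma=\one_x$ and $c=1/v$, and let $M_v^\omega(x,\cdot)$ be the resulting $\sigma'$. Then $u^\omega_{x,v}$ increases with $v$, and
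\begin{equation}\label{odometer_bounds}
 |\supp u^\omega_{x,v}|\leq v,\qquad\|Lu^\omega_{x,v}\|_1\leq2,\qquad\|M_v^\omega(x,\cdot)\|_2^2\leq\frac1v.
\end{equation}
For every function $f$ there is the mean value formula
\begin{equation}\label{mean_value}
 f(x)-M_v^\omega f(x)=\ip{u^\omega_{x,v}}{(L+\omega)f}.
\end{equation}
Write $M_v=M_v^0$, and put $M_v=M_n$ for $v>n$. Note that $M_nf$ is the mean of $f$.

The hypothesis \eqref{hypothesis} enters only through the next lemma.

\begin{lemma}\label{cycle_lemma}
There is a set $F$ of pairs of adjacent non-sink vertices such that $G$ stays connected when all edges joining these pairs are deleted. It may be chosen so that the set $V_0$ of endpoints has $|V_0|\geq\kappa n$, and each $y\in V_0$ lies in at least $\kappa D/2$ pairs. Moreover,
\begin{equation}\label{time_range}
 1\leq T_v(y)\leq4v^3/\kappa\qquad(y\in V_0,\ 1\leq v<n).
\end{equation}
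\end{lemma}

\begin{proof}
Take a spanning tree of the underlying simple graph which contains every edge at $s$, and begin with the $\beta(G)$ pairs outside it. As long as some vertex lies in at least one but fewer than $\kappa D/2$ pairs, delete those pairs. At least $\kappa Dn/2$ pairs survive, so $|V_0|\geq\kappa n$.

The lower bound in \eqref{time_range} follows from $\tau_{\{y\}}(y)=D/\deg y$. For the upper bound, let $y \in \Omega$ and $|\Omega|\leq v$. Then $\tau_\Omega(y)\leq vg_\Omega(y,y)$, and $g_\Omega(y,y)$ is $D$ times the effective resistance from $y$ to $\Omega^c$. If $v\leq\kappa D/4$, at least $\kappa D/4$ edges join $y$ to $\Omega^c$, so $g_\Omega(y,y)\leq4/\kappa$. Otherwise a path of length at most $v$ gives $g_\Omega(y,y)\leq Dv\leq4v^2/\kappa$.
\end{proof}

\section{Ensembles of prevectors}\label{ensemble_section}

Say that $\nu$ is \emph{admissible} if it is a non-empty sum of dipoles $\pm(\one_x-\one_y)$ over pairwise disjoint pairs $\{x,y\}\in F$. For any $\nu$ of sum zero, let $\xi_\nu$ be the solution of $L\xi_\nu=\nu$ with mean zero.

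Fix $0<\delta<\frac1{100}$. In Sections \ref{ensemble_section}--\ref{spectrum_section} implied constants depend only on $\kappa$ and $\delta$. The scale $v$ is at least a large constant $v_*$, chosen after them, and $o(\cdot)$ refers to $v\to\infty$. Put
\[
 \ell=\log\log v,\qquad m=v^{1-\delta},\qquad\eta=(\log v)^{-3}.
\]
Write $X\ll Y$ for $X=O(Y)$, and $X\lesssim Y$ for $X\leq e^{O(\ell^7)}Y$. The last factor is smaller than any fixed power of $v$.

An \emph{ensemble of scale $v$ and size $A\geq1$} consists of a set $B\subset V_0$ and, for each $z\in B$, a probability law $P_z$ on admissible prevectors $\nu$, with expectation $\E_z$, such that the following hold.
\begin{enumerate}
\item[(E1)] $|B|\geq e^{-\ell^3}n$.
\item[(E2)] There is a kernel $R$ of some duration $t\leq\min_{z\in B}T_m(z)^{1-\delta^3}$ such that
\[
 P_z(y\in\supp\nu)\leq e^{\ell^5}R(z,y)\qquad(z\in B,\ y\in V).
\]
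\item[(E3)] Almost surely, $|\supp\nu|\leq\log v$ and $\|\xi_\nu-M_v\xi_\nu\|_2\leq A$.
\item[(E4)] If $v<n$, then for every $f$ with $|\supp f|\leq v$,
\[
 \sum_{z\in B}\E_z\ip{\nu}{f}^2\leq A^2e^{\ell^7}\|Lf\|_1^2.
\]
\end{enumerate}
Condition (E3) bounds the potential up to volume $v$, and is the object of the construction. Condition (E2) keeps $\nu$ close to $z$. Condition (E4) is a cruder bound than (E3), but applies to all local test functions.

A \emph{refinement} of an ensemble is obtained by keeping at least a fraction $(\log v)^{-4}$ of $B$ and conditioning each remaining $P_z$ on an event of probability at least $\frac14$. The bounds of (E2) and (E4) persist with an extra factor 4. If a set $\sX$ of prevectors has $\sum_zP_z(\sX)\leq|B|/4$, then $P_z(\sX)\leq\frac12$ for at least half of the $z\in B$. Keeping these vertices and conditioning on $\nu \notin \sX$ is called \emph{pruning} $\sX$.

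\begin{lemma}\label{base_lemma}
If $n>v_*$, there is an ensemble of scale $v_*$ and size $A_0=A_0(\kappa,v_*)$.
\end{lemma}

\begin{proof}
For $z\in V_0$ let $P_z$ be uniform on the dipoles $\one_z-\one_y$ with $\{z,y\}\in F$. The equation $(I+L)Q_1(z,\cdot)=\one_z$ shows that $Q_1(z,z)\geq\frac12$ and that $Q_1(z,y)\geq\frac1{4D}$ for these $y$. Thus $P_z(y\in\supp\nu)\leq\frac8\kappa Q_1(z,y)$ for all $y$, which gives (E2) with $t=1$.

If $|\supp f|\leq v_*$ then $|f(y)|\leq T_{v_*}(y)\|Lf\|_1$, and the dipoles meeting $\supp f$ have total weight at most $8v_*/\kappa$. By \eqref{time_range},
\[
 \sum_z\E_z\ip{\nu}{f}^2\leq C_0\|Lf\|_1^2,\qquad C_0=C_0(\kappa,v_*).
\]
By \eqref{odometer_bounds} and \eqref{mean_value} it follows that $\sum_z\E_z\|\xi_\nu-M_{v_*}\xi_\nu\|_2^2\leq4C_0n$. For $A_0$ large enough, the dipoles violating (E3) may be pruned, and then (E1)--(E4) all hold.
\end{proof}

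The inductive step nearly cubes the scale, while the square of the size is nearly doubled. It is proved in Section \ref{spectrum_section}.

\begin{proposition}\label{step_proposition}
If there is an ensemble of scale $v\in[v_*,n)$ and size $A$, then there is an ensemble of some scale $w\in[v^{3-11\delta},v^3]$ and size $\sqrt{2+\delta}\,A$.
\end{proposition}

\section{Clustering of prevectors}\label{cluster_section}

In this section $(B,(P_z))$ is a refinement of an ensemble of scale $v<n$ and size $A$, and it is assumed that, for some number $T$,
\[
 T\leq T_m(z)\leq2T\qquad(z\in B).
\]
Put $\rho=|B|/n$, so that $\rho^{-1}\leq e^{O(\ell^3)}$.

\subsection{Testing against non-negative functions}
The first lemma spreads each law over about $m$ vertices, in such a way that $\ip{\nu}{\psi}$ is small whenever $\psi$ is nearly superharmonic and nearly minimal at $z$.

\begin{lemma}\label{test_lemma}
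There are a set $\tilde B\subset B$ with $|\tilde B|\geq|B|/4$, a kernel $\tilde R$ of duration $\lesssim T$, a number $\Xi\lesssim A\sqrt m$, and laws $\tilde P_z$, $z\in\tilde B$, on the prevectors which occur in the refinement, with the following properties.
\begin{enumerate}
\item[(i)] For all $y\in V$, the probability $\tilde P_z(y\in\supp\nu)$ is at most $e^{\ell^5+O(\ell^3)}\tilde R(z,y)$, and is also $\lesssim1/m$.
\item[(ii)] If $\psi\geq0$, $L\psi\geq-1$ and $\psi(z)\leq2T$, then $\tilde P_z(|\ip{\nu}{\psi}|>\Xi)\ll\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1.} For $y$ in a set $B'\subset B$ with $|B'|\geq|B|/2$, laws $P'_y$ are constructed which satisfy
\begin{equation}\label{first_intensity}
 P'_y(x\in\supp\nu)\leq e^{\ell^5+O(\ell^3)}R'(y,x)
\end{equation}
for a kernel $R'$ of duration $O(T)$, and, for some $\Xi_0\lesssim A\sqrt m$,
\begin{equation}\label{first_test}
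 P'_y(|\ip{\nu}{\psi}|>\Xi_0)\ll\eta\quad\text{whenever }\psi\geq0,\ L\psi\geq-1,\ \psi(y)\leq T.
\end{equation}
For such $\psi$, \eqref{first_intensity} and \eqref{kernel_bounds} imply
\begin{equation}\label{psi_mean}
 \E'_y\sum_{x\in\supp\nu}\psi(x)\lesssim T.
\end{equation}
If $T\leq\sqrt m$, take $B'=B$ and $P'_y=P_y$. Then \eqref{first_test} follows from \eqref{psi_mean} by Markov's inequality.

Suppose now that $T>\sqrt m$, so that the duration $t$ in (E2) satisfies $t/T\ll m^{-\delta^3/2}$. Let $u$ be the odometer for $\sigma=1$ and $c=\frac2\rho\one_B$, and let $B'=B\setminus\supp u$. Lemma \ref{odometer_lemma} gives $|B'|\geq|B|/2$. Fix $y\in B'$, choose $\Omega$ with $|\Omega|\leq m$ and $\tau_\Omega(y)\geq T$, and put $q=Q_{8T}(y,\cdot)$.

The function $f=\tau_\Omega-u$ satisfies $Lf\leq\frac2\rho\one_B$, so $f\leq2T$ by (c). Hence
\[
 \left(L+\frac1{8T}\right)f\leq\frac2\rho\one_B+\frac14,
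\]
and $f\leq0$ outside $\Omega$. The Green's function of $L+\frac1{8T}$ on $\Omega$ is bounded both by $g_\Omega$ and by $8TQ_{8T}$. By comparison,
\[
 T\leq f(y)\leq\frac{16T}\rho\sum_{x\in B\cap\Omega}q(x)+\frac{\tau_\Omega(y)}4.
\]
As $\tau_\Omega(y)\leq2T$, the sum is at least $\rho/32$. The points with $q(x)<\rho/(64m)$ contribute at most half of this. Thus, for some $a\geq\rho/(64m)$, the set
\[
 \sC=\{x\in B\cap\Omega:a\leq q(x)<2a\}
\]
satisfies $a|\sC|\gg\rho/\log v$. In particular $1/a\lesssim|\sC|\leq m$. Define
\[
 \chi=\frac4a\left(\min(q,a)-\min\left(q,\frac a4\right)\right).
\]
Then $0\leq\chi\leq3$, $\chi=3$ on $\sC$, and $|\supp\chi|\leq4/a\leq v$. Since $Lq=(\one_y-q)/(8T)$, fact (b) gives $\|L\chi\|_1\leq2/(aT)$. By (E2) and \eqref{kernel_bounds},
\[
 \sum_{x\in\sC}P_x(\supp\nu\not\subset\{\chi\geq1\})\lesssim\sum_{x\in\sC}R(3-\chi)(x)\leq\|R\chi-\chi\|_1\leq\frac{2t}{aT},
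\]
so the left side is $o(|\sC|)$. Let $P'_y$ be the mixture $|\sC|^{-1}\sum_{x\in\sC}P_x$, conditioned on $\supp\nu\subset\{\chi\geq1\}$. Then
\[
 P'_y\leq\frac2{|\sC|}\sum_{x\in\sC}P_x\ll\frac{\log v}\rho\sum_{x\in B}q(x)P_x,
\]
which proves \eqref{first_intensity} with $R'=Q_{8T}R$.

Let $\psi$ be as in \eqref{first_test}. By \eqref{psi_mean} there is $h\lesssim T$ such that, with probability at least $1-\eta$, $\psi\leq h$ on $\supp\nu$. On this event $\psi$ agrees on $\supp\nu$ with $\psi_1=\min(\psi,h\chi)$. The function $\psi_1$ is supported in $\supp\chi$, and $L\psi_1\geq-\one_{\supp\chi}-h|L\chi|$ by (b). Hence $\|L\psi_1\|_1\lesssim|\sC|$ by (a), and (E4) gives
\[
 \E'_y\ip{\nu}{\psi_1}^2\lesssim\frac{A^2|\sC|^2}{|\sC|}\leq A^2m.
\]
Chebyshev's inequality completes the proof of \eqref{first_test}.

\emph{Step 2.} Let $Q=Q_{16T/\rho}$, and let $\tilde B$ consist of the $z\in B'$ with $\sum_{y\in B'}Q(z,y)\geq\rho/4$. The set $S=B'\setminus\tilde B$ satisfies
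\[
 |S|^2/n\leq\ip{\one_S}{Q\one_S}\leq\rho|S|/4,
\]
so $|\tilde B|\geq|B|/4$. Fix $z\in\tilde B$, and now let $f=(Q(z,\cdot)-1/m)^+$ and $\Omega=\supp f$. Then $|\Omega|\leq m$, and $Lf\leq LQ(z,\cdot)\leq\frac\rho{16T}\one_z$ on $\Omega$. Therefore
\[
 \sum f=\ip{Lf}{\tau_\Omega}\leq\frac{\rho\,\tau_\Omega(z)}{16T}\leq\frac\rho8.
\]
It follows that the weights $\min(Q(z,y),1/m)$, $y\in B'$, have sum at least $\rho/8$. Choose $y$ with probability proportional to these weights, then choose $\nu$ from $P'_y$, and call the resulting law $\tilde P_z$.

Property (i) follows from \eqref{first_intensity} with $\tilde R=QR'$, using for its second part that $R'$ is doubly stochastic. If $\psi$ is as in (ii), then $\psi(y)$ has mean $\lesssim T$ by \eqref{kernel_bounds}. So there is $1\leq h\lesssim1$ such that $\psi(y)\leq hT$ with probability at least $1-\eta$. Applying \eqref{first_test} to $\psi/h$ proves (ii).
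\end{proof}

\subsection{Gaussian fields near a maximum}
A \emph{field} is a centered Gaussian random function $\phi$ on $V$. Write $\sd$ for standard deviation, and put
\[
 [\phi]_w=\frac1n\sum_{y\in V}\gamma(y),\qquad\gamma(y)=\sd(L\phi(y))+\one_B(y)\frac{\sd(\phi(y))}{T_w(y)}.
\]
This is a seminorm, which does not increase when $w$ grows or $B$ shrinks. The next lemma shows that a field with $[\phi]_w\leq1$ is nearly constant near a typical vertex, after a deterministic shift, with probability about $m/w$ or more.

\begin{lemma}\label{flat_lemma}
Let $v\leq w\leq v^3$. There are $p\gtrsim m/w$ and $\Xi'\lesssim A\sqrt m$ such that the following holds for each field with $[\phi]_w\leq1$. For all but $\eta|B|$ vertices $z\in\tilde B$ there are a deterministic function $f_0$ and an event $\sE$, determined by $\phi$, such that
\[
 \Prob(\sE)\geq p,\qquad\Prob\left(|\ip{\nu}{\phi+f_0}|>\Xi'\mid\sE\right)\ll\eta,
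\]
where $\nu$ has law $\tilde P_z$ and is independent of $\phi$. If $T_w\leq\Lambda T$ on $B$ for some $\Lambda\geq1$, the same is true with $p$ and $\Xi'$ replaced by $\frac13$ and $\Lambda\Xi'$.
\end{lemma}

\begin{proof}
First the Gaussian tails are removed. Let $K=\log v$ and $\sigma=|L\phi|+\one_B|\phi|/T_w$. If $\sum\sigma\leq\sum(K\gamma+1)$, let $u_0$ be the odometer for $\sigma$ and $c=K\gamma+1$, and let $Z=\supp u_0$. Otherwise let $Z=V$. In either case $|Z|\leq\sum(\sigma-K\gamma)^+$; in the first, this follows from (a) on summing $\sigma-Lu_0=K\gamma+1$ over $Z$. The Gaussian tail bound then gives $\E|Z|\leq nv^{-20}$. By Lemma \ref{test_lemma}(i) and Markov's inequality, all but $\eta|B|/2$ vertices $z\in\tilde B$ satisfy
\begin{equation}\label{tails}
 \Prob(z\in Z)+\Prob(Z\cap\supp\nu\neq\emptyset)\leq v^{-10},\qquad\nu\sim\tilde P_z.
\end{equation}

It suffices to show that any set of at least $\eta|B|/2$ vertices satisfying \eqref{tails} contains one for which the conclusion holds. By \eqref{time_range}, such a set has a subset $S$ with $|S|\gtrsim n$ on which $T'\leq T_w\leq2T'$ for some $T'\leq\infty$. Fix $b_1\lesssim1$ with $b_1|S|\geq2(K+1)n$. Let $u$ be the odometer for the mass $K\gamma+1$ and the capacity $b_1\one_S$. It is deterministic, it vanishes at some $y_0\in S$, and
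\[
 Lu\geq K\gamma+1-b_1\one_S.
\]
The event $\sE_0=\{y_0\notin Z,\ \phi(y_0)\geq0\}$ has probability at least $\frac13$. On it, $\phi_1=\phi-u_0-u$ satisfies
\[
 \phi_1(y_0)\geq0,\qquad L\phi_1+\one_B\frac{|\phi|}{T_w}\leq b_1\one_S.
\]
By (c), $\phi_1$ has a maximum at some $x\in S$. There $L\phi_1(x)\geq0$, so if $w<n$ then $|\phi(x)|\leq b_1T_w(x)$. Consequently
\begin{equation}\label{ceiling}
 \phi_1\leq2b_1T'\quad\text{on }V.
\end{equation}

If $T_w\leq\Lambda T$ on $B$, then $\psi=(2b_1T'-\phi_1)/(\Lambda b_1)$ meets the conditions of Lemma \ref{test_lemma}(ii) at $y_0$. When $\supp\nu$ avoids $Z$, $\ip{\nu}{\phi-u}=-\Lambda b_1\ip{\nu}{\psi}$, because $\nu$ has sum zero. In view of \eqref{tails}, this proves the last assertion with $z=y_0$, $\sE=\sE_0$, $f_0=-u$ and any $\Xi'\geq b_1\Xi$.

For the main assertion, when $w<n$ choose $\Omega$ with $|\Omega|\leq w$ and $\tau_\Omega(y_0)\geq T'$. When $w\geq n$ take $\Omega=V$ and read $\tau_\Omega$ as 0. On $\sE_0$ put
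\[
 \Phi=\phi_1+3b_1\tau_\Omega-(3b_1+1)u,\qquad b_2=b_1(3b_1+2).
\]
Then
\begin{equation}\label{Phi_laplacian}
 L\Phi\leq b_2\one_S-1,
\end{equation}
and by \eqref{ceiling}, $\Phi<\Phi(y_0)$ outside $\Omega$. Let $x$ be a maximum point of $\Phi$. By \eqref{Phi_laplacian}, $x\in S$. Set
\[
 \psi=(\Phi(x)-\Phi)/b_2,\qquad U=\{\psi\leq2T\},
\]
so that $\psi\geq0$ and $L\psi\geq-1$.

The set $U$ has more than $m$ points. Otherwise $\psi+\tau_U$ would be superharmonic on $U$ and greater than $2T$ outside $U$, while its value at $x$ is at most $T_m(x)\leq2T$. Summing \eqref{Phi_laplacian} over $U$ and using (a) now gives $|U\cap S|\geq m/b_2$. Also, either $y_0\in U$, or else $\Phi>\Phi(y_0)$ on $U$ and so $U\subset\Omega$. Hence, on $\sE_0$,
\[
 \one(y_0\in U)+\frac{b_2}m\sum_{z\in S\cap\Omega}\one(z\in U)\geq1.
\]
Taking expectations, for some $z\in S$ the event $\sE=\sE_0\cap\{z\in U\}$ has probability at least $p=m/(6b_2w)$. On $\sE$, Lemma \ref{test_lemma}(ii) applies to $\psi$ at $z$. With $f_0=3b_1\tau_\Omega-(3b_1+2)u$, one has $\ip{\nu}{\phi+f_0}=-b_2\ip{\nu}{\psi}$ unless $\supp\nu$ meets $Z$. Given $\sE$, the latter has probability at most $v^{-10}/p\leq\eta$. The claim follows with $\Xi'=b_2\Xi$.
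\end{proof}

For $z$ as in the lemma, Markov's inequality shows that, outside a set of $\nu$ of $\tilde P_z$-probability $O(\eta)$, the Gaussian variable $\ip{\nu}{\phi}$ lies in a fixed interval of length $2\Xi'$ with probability at least $p/2$. Its standard deviation is then $O(\Xi'/p)$. The two assertions of the lemma thus give, for these $\nu$,
\begin{align}
 \sd\ip{\nu}{\phi}&\lesssim Aw/\sqrt m,\label{growth}\\
 \sd\ip{\nu}{\phi}&\lesssim A\Lambda\sqrt m\qquad\text{if }T_w\leq\Lambda T\text{ on }B.\label{slow_growth}
\end{align}

\subsection{The number of clusters}
A \emph{system up to scale $w$} is a family of $O(\log v)$ independent fields $\phi_j$, together with scales $w_j\in[v,w]$ such that $[\phi_j]_{w_j}\ll w_j^{-1/2}$. It defines a seminorm on prevectors,
\[
 \|\nu\|_*^2=\sum_j\Var\ip{\nu}{\phi_j}.
\]
Used directly, Lemma \ref{flat_lemma} would sort the prevectors near $z$ into about $w/m$ clusters for this seminorm. The next lemma improves this to about $\sqrt{w/m}$, which is the count for a single moment. The interpolation in its proof is an elementary relative of the (B) inequality of Cordero-Erausquin, Fradelizi and Maurey \cite{CFM04}.

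\begin{lemma}\label{cluster_lemma}
Let $w=v^{3-8\delta}$, and let a system up to scale $w$ be given. For at least $|B|/8$ vertices $z\in\tilde B$, some set of $\tilde P_z$-probability at least $\frac12$ can be partitioned into at most $mv^{-\delta/4}$ classes, each of $\|\cdot\|_*$-diameter at most $Av^{-\delta^2/2}$.
\end{lemma}

\begin{proof}
For real $\theta$ put $\phi^{(\theta)}=\sum_j(w_j/m)^\theta\phi_j$. Then $[\sqrt m\,\phi^{(1/2)}]_w\ll\log v$. After normalizing, apply Lemma \ref{flat_lemma} to this field at scale $w$, and \eqref{growth} to each $\sqrt{w_j}\,\phi_j$ at scale $w_j$. In all, $O(\eta\log v)|B|$ vertices are excluded. Fix any other $z\in\tilde B$, and let $r=\lceil(\log v)^2\rceil$. There are then a number $A_1\lesssim A$, a function $f_0$, and an event $\sE$ of probability at least $p\gtrsim m/w$, such that
\begin{equation}\label{upper_endpoint}
 \Prob\left(|\ip{\nu}{\phi^{(1/2)}+f_0}|>A_1/\sqrt r\mid\sE\right)\ll\eta,
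\end{equation}
and such that the set
\[
 \sX=\left\{\nu:\sd\ip{\nu}{\phi^{(-1/2)}}\leq A_1/\sqrt r\right\}
\]
has $\tilde P_z$-probability $1-o(1)$.

Let $P$ be $\tilde P_z$ conditioned on any subset $\sX'\subset\sX$ of probability at least $\frac14$. For a sample $\nu_1,\dots,\nu_r$ drawn independently from $P$, define
\[
 \Theta(\theta)=\E_\phi\exp\left(-\sum_{i=1}^r\frac{\ip{\nu_i}{\phi^{(\theta)}}^2}{2A_1^2}\right)=\det\Big(I+\sum_j(w_j/m)^{2\theta}\Gamma_j\Big)^{-1/2},
\]
where $\Gamma_j$ is the covariance matrix of $(\ip{\nu_i}{\phi_j}/A_1)_{i\leq r}$. By the Cauchy--Binet formula, the determinant is a polynomial in the numbers $(w_j/m)^{2\theta}$ with non-negative coefficients. Hence $\log\Theta$ is concave.

Jensen's inequality gives $\Theta(-\frac12)\geq e^{-1/2}$. Since $r\eta=o(1)$, \eqref{upper_endpoint} shows that, with probability at least $\frac12$ over the sample,
\[
 \Prob_\phi\left(\max_i|\ip{\nu_i}{\phi^{(1/2)}+f_0}|\leq A_1/\sqrt r\right)\geq p/2.
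\]
For a centered Gaussian vector $Y$, the function $y\mapsto\E e^{-|Y+y|^2/2}$ has positive Fourier transform, and so is largest at $y=0$. Thus $\Theta(\frac12)\gg p$ for these samples, and by concavity
\[
 \Theta(\delta)\gg p_1:=p^{1/2+\delta}.
\]

Let $h(\phi)=\E_{\nu\sim P}\exp(-\ip{\nu}{\phi^{(\delta)}}^2/2A_1^2)$. Averaging over the sample gives $\E_\phi h(\phi)^r\gg p_1$. Since $p_1\geq v^{-2}$, $(0.9)^r=o(p_1)$, and it follows that $\Prob(h(\phi)\geq0.9)\gg p_1$. By the inequality $1-\cos y\leq3(1-e^{-y^2/2})$, on this event $\E_\nu\cos(\ip{\nu}{\phi^{(\delta)}}/A_1)\geq0.7$. So, for $\nu,\nu'$ independent with law $P$,
\[
 \E_{\nu,\nu'}\exp\left(-\frac{\Var\ip{\nu-\nu'}{\phi^{(\delta)}}}{2A_1^2}\right)=\E_\phi\left|\E_\nu e^{i\ip{\nu}{\phi^{(\delta)}}/A_1}\right|^2\gg p_1.
\]
As $w_j/m\geq v^\delta$, the variance is at least $v^{2\delta^2}\|\nu-\nu'\|_*^2$. The pairs at distance more than $d=\frac14Av^{-\delta^2/2}$ therefore contribute $o(p_1)$ to the left side. Hence, for a constant $c_1>0$, some point of $\sX'$ is \emph{heavy}, meaning that the ball of radius $d$ about it has $\tilde P_z$-probability at least $c_1p_1$.

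Since $\sX'$ was arbitrary, the points of $\sX$ which are not heavy have probability less than $\frac14$, and the heavy points have probability at least $\frac12$. A maximal set of heavy points at mutual distances greater than $2d$ has at most $(c_1p_1)^{-1}$ elements. It yields a partition of the heavy points into as many classes, of diameter at most $4d$. Finally,
\[
 p_1^{-1}\lesssim v^{(2-7\delta)(1/2+\delta)}\leq v^{1-3\delta/2}=mv^{-\delta/2}.\qedhere
\]
\end{proof}

\section{Construction of the slowly decaying characters}\label{spectrum_section}

\subsection{Passing from one scale to the next}
Let $v<n$, $v<w\leq v^3$ and $\emptyset\neq B\subset V_0$. If $w<n$, assume that $T'\leq T_w\leq2T'$ on $B$, and put
\begin{equation}\label{killed_potential}
 \omega=\one_B/T',\qquad\zeta_\nu=(L+\omega)^{-1}\nu.
\end{equation}
The killed potential $\zeta_\nu$ is used only to recover (E4) at scale $w$. If $w\geq n$ it is not needed, and all terms containing it are omitted.

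\begin{lemma}\label{field_lemma}
There is a system up to scale $w$ such that, for all $\nu$ of sum zero,
\[
 \|M_v\xi_\nu-M_w\xi_\nu\|_2+\|M_v^\omega\zeta_\nu\|_2\ll\sqrt{\log v}\,\|\nu\|_*.
\]
\end{lemma}

\begin{proof}
Divide $[v,\min(w,n)]$ into $O(\log v)$ intervals $[v',v'']$ with $v''\leq2v'$. For each interval and each $\omega'\in\{0,\omega\}$, define a field of scale $v''$ by
\[
 \phi=\sum_xW_xd_x,\qquad d_x=u^{\omega'}_{x,v''}-u^{\omega'}_{x,v'},
\]
where the $W_x$ are independent standard Gaussians, chosen afresh for each field. By \eqref{mean_value}, $\Var\ip{\nu}{\phi}$ equals $\|(M_{v'}-M_{v''})\xi_\nu\|_2^2$ or $\|(M_{v'}^\omega-M_{v''}^\omega)\zeta_\nu\|_2^2$ in the two cases.

The function $(L+\omega')d_x=M^{\omega'}_{v'}(x,\cdot)-M^{\omega'}_{v''}(x,\cdot)$ is bounded by $2/v''$ and has squared norm $O(1/v'')$. Since $d_x$ is supported on at most $v''$ points, comparison with the exit time gives $|d_x|\leq2T_{v''}/v''$. Therefore
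\[
 \sum_y\Var((L+\omega')\phi(y))+\sum_y\frac{\Var(\phi(y))}{T_{v''}(y)^2}\ll\frac n{v''}.
\]
As $\omega'\leq2/T_{v''}$, the Cauchy--Schwarz inequality gives $[\phi]_{v''}\ll(v'')^{-1/2}$.

If $w<n$, add the field $\phi=(L+\omega)^{-1}\sum_xW_xM_w^\omega(x,\cdot)$, of scale $w$, for which $\Var\ip{\nu}{\phi}=\|M_w^\omega\zeta_\nu\|_2^2$. The matrix $(L+\omega)^{-1}$ is symmetric, has non-negative entries, and maps $\omega$ to 1. Hence, by \eqref{odometer_bounds},
\[
 \sum_y\omega(y)\sd(\phi(y))\leq\sum_y\sd((L+\omega)\phi(y))\leq\frac n{\sqrt w}.
\]
Since $\one_B/T_w\leq\omega$, this gives $[\phi]_w\ll w^{-1/2}$. The claimed inequality follows by telescoping.
\end{proof}

The next lemma converts a bound for $\zeta_\nu$ into (E4).

\begin{lemma}\label{recovery_lemma}
Let $w<n$. Let $\pi$ be a finite measure on admissible prevectors such that $\pi(y\in\supp\nu)\leq K$ for all $y$, and $\|\zeta_\nu\|_2\leq a$ almost everywhere. If $|\supp f|\leq w$, then
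\[
 \int\ip{\nu}{f}^2d\pi\leq9Ka^2(1+\log w)\|Lf\|_1^2.
\]
\end{lemma}

\begin{proof}
Let $\Omega=\supp f$, and restrict $\pi$ to the prevectors which meet $\Omega$, so that its mass is at most $Kw$. Fix $x \in V$ and $1\leq v'\leq w$. If $\supp\nu$ avoids $\supp u^\omega_{x,v'}$, then $\zeta_\nu(x)=M_{v'}^\omega\zeta_\nu(x)$ by \eqref{mean_value}, and so $\zeta_\nu(x)^2\leq a^2/v'$. Thus $\pi(\zeta_\nu(x)^2>a^2/v')\leq Kv'$. Integration of this tail bound gives
\[
 \int\zeta_\nu(x)^2d\pi\leq Ka^2(1+\log w).
\]
By (c), the function $\sum_yg_\Omega(\cdot,y)\omega(y)$ has its maximum in $B$, where it is at most $\tau_\Omega/T'\leq2$. Since $f(y)=\sum_xg_\Omega(x,y)Lf(x)$, it follows that $\|\omega f\|_1\leq2\|Lf\|_1$. Now apply Minkowski's inequality to $\ip{\nu}{f}=\sum_x\zeta_\nu(x)(L+\omega)f(x)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{step_proposition}]
Let $w_+=v^{3-8\delta}$ and $w_-=w_+^{1-\delta}\geq v^{3-11\delta}$. By \eqref{time_range}, after keeping a fraction $\gg(\log v)^{-3}$ of $B$, each of $T_m$, $T_{w_-}$, $T_{w_+}$ is either infinite or constant to within a factor 2 on $B$. Let $T\leq T_m\leq2T$ on $B$. One of the following cases holds.
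\begin{enumerate}
\item[I.] $T_{w_-}\leq2v^{\delta^2}T$ on $B$. In this case put $w=w_-$.
\item[II.] $T_{w_-}\geq v^{\delta^2}T$ on $B$. In this case put $w=w_+$.
\end{enumerate}
Define $\omega$ and $\zeta_\nu$ by \eqref{killed_potential}, and take the system of Lemma \ref{field_lemma}. These are kept fixed when $B$ is reduced below. If $w<n$, then \eqref{odometer_bounds}, \eqref{mean_value} and (E4) give
\[
 \sum_z\E_z\|\zeta_\nu-M_v^\omega\zeta_\nu\|_2^2=\sum_x\sum_z\E_z\ip{\nu}{u^\omega_{x,v}}^2\leq4nA^2e^{\ell^7}.
\]
After pruning, it may be assumed that almost surely
\begin{equation}\label{local_killed}
 \|\zeta_\nu-M_v^\omega\zeta_\nu\|_2^2\leq A^2e^{\ell^7+O(\ell^3)}.
\end{equation}
Call a prevector \emph{small} if $\|\nu\|_*\leq Av^{-\delta^2/2}$.

\emph{Case I.} Here no pairing is needed, because at least half of the $z\in B$ give probability at least $\frac12$ to the small prevectors. If not, keeping the other vertices and conditioning on $\nu$ not being small would give a refinement in which no small prevector occurs. Apply \eqref{slow_growth} to this refinement, with $\Lambda=2v^{\delta^2}$, for each of the $O(\log v)$ fields $\sqrt{w_j}\,\phi_j$. Since $\eta\log v=o(1)$, some prevector of the refinement satisfies all of the resulting bounds. It has
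\[
 \|\nu\|_*\lesssim Av^{\delta^2}\sqrt{m/v}=Av^{\delta^2-\delta/2},
\]
and so is small, a contradiction. The new ensemble is obtained by keeping the vertices just described and conditioning on $\nu$ being small. The old kernel $R$ is retained; its duration is still permitted, since $T_{w^{1-\delta}}\geq T_m$.

\emph{Case II.} The new set $B$ consists of the vertices $z$ given by Lemma \ref{cluster_lemma}. For each of them, discard the classes of $\tilde P_z$-probability less than $v^{\delta/4}/(4m)$. The remaining classes have total probability at least $\frac14$. Choose one of these in proportion to its probability, and choose $\nu_1,\nu_2$ independently from $\tilde P_z$ conditioned on the class. Each $\nu_i$ has law at most $4\tilde P_z$, and $\nu=\nu_1-\nu_2$ is small.

By Lemma \ref{test_lemma}(i), the supports of $\nu_1$ and $\nu_2$ meet with probability $\lesssim v^{-\delta/4}$. Given the class, the vectors $\xi_{\nu_i}-M_v\xi_{\nu_i}$ are independent, identically distributed, and of norm at most $A$. Hence $\E\|\xi_\nu-M_v\xi_\nu\|_2^2\leq2A^2$. By Markov's inequality, with probability at least $\delta/6$ the supports are disjoint and
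\begin{equation}\label{doubling}
 \|\xi_\nu-M_v\xi_\nu\|_2^2\leq(2+\delta/2)A^2.
\end{equation}
The new law at $z$ is that of $\nu$, conditioned on this event. Thus $\nu$ is admissible. The new kernel is $\tilde R$, whose duration is $\lesssim T\leq v^{-\delta^2}T_{w_-}(z)$. Since $T_{w_-}(z)$ is either infinite or at most $v^{10}$, this duration is at most $T_{w_-}(z)^{1-\delta^3}$, as (E2) requires at scale $w$.

\emph{Verification of the conditions.} Since $3-11\delta>e$, $\log\log w\geq\ell+1$. In both cases the new set $B$ has at least $e^{-\ell^3-O(\ell)}n$ points, and the probability that $y\in\supp\nu$ is at most $e^{\ell^5+O(\ell^3)}$ times the kernel. This gives (E1) and (E2). Each new prevector has at most $2\log v\leq\log w$ points in its support, is small, and satisfies \eqref{doubling}. By Lemma \ref{field_lemma},
\[
 \|\xi_\nu-M_w\xi_\nu\|_2\leq\sqrt{2+\delta/2}\,A+o(A)\leq\sqrt{2+\delta}\,A,
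\]
which is (E3). If $w<n$, Lemma \ref{field_lemma} and \eqref{local_killed} also give $\|\zeta_\nu\|_2^2\leq A^2e^{\ell^7+O(\ell^3)}$. Lemma \ref{recovery_lemma}, applied to the sum of the new laws, then proves (E4), with constant $A^2e^{\ell^7+O(\ell^5)}\leq A^2e^{(\ell+1)^7}$.
\end{proof}

\subsection{Proof of Theorem \ref{spectrum_theorem}}
Choose $\delta$ so small that
\[
 \alpha'=\frac{\log(2+\delta)}{\log(3-11\delta)}<\alpha.
\]
Starting from Lemma \ref{base_lemma}, apply Proposition \ref{step_proposition} until the scale $v$ lies in $[n,n^3]$. At most $\log\log(n^3)/\log(3-11\delta)$ steps are taken. As $M_v\xi_\nu=0$ at this scale, each prevector of the final ensemble satisfies
\[
 \|\xi_\nu\|_2^2\leq A_0^2(3\log n)^{\alpha'}.
\]
Among these prevectors take a maximal family $\nu_1,\dots,\nu_k$ with disjoint supports. Every prevector of the ensemble meets one of them, so (E1)--(E3) give $e^{-\ell^3}n\leq ke^{\ell^5}\log v$. For large $n$ this implies $k\geq n\exp(-(\log\log n)^6)$.

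For admissible $\nu$, the function $\xi=(\xi_\nu-\xi_\nu(s))/D$ vanishes at $s$ and has $\Delta\xi=\nu$. It defines a character, with
\[
 |\hat\mu(\xi)|\geq\frac1n\sum_x\cos\left(\frac{2\pi\xi_\nu(x)}D\right)\geq1-\frac{2\pi^2\|\xi_\nu\|_2^2}{D^2n}.
\]
For $\nu=\nu_i$ and $n$ large, this is the required estimate.

It remains to check that the characters are dissociated. A non-trivial combination $\nu$ of the $\nu_i$ with coefficients in $\{0,\pm1\}$ is admissible. If its character is trivial, then $\xi$ is integer valued and not constant. Let $U$ be the set on which $\xi$ is largest. Then $\sum_U\Delta\xi$ is at least the number of edges leaving $U$. On the other hand, $\sum_U\nu$ is at most the number of pairs of $F$ with exactly one point in $U$. The second number is strictly smaller than the first, since $G$ is connected without the pairs of $F$. This contradiction completes the proof. \qed

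\section{Entropy and the cut-off phenomenon}\label{cutoff_section}

In this section implied constants are absolute unless indicated. Let $\Ent(t)$ be the relative entropy of $\mu^{*t}$ with respect to $\bU$, which is non-increasing in $t$. The first lemma is the gap estimate of \cite{JLP19}, with a constant valid for multiple edges.

\begin{lemma}\label{gap_lemma}
Each non-trivial character satisfies $|\hat\mu(\xi)|\leq1-4/(D^2n)$.
\end{lemma}

\begin{proof}
Add a constant and an integer valued function to $\xi$ so that $\sum e(\xi(x))\geq0$ and $|\xi|\leq\frac12$. Then $\Delta\xi$ is a non-zero integer vector of sum zero, so it is non-zero at some $x\neq s$. Row $x$ of $\Delta$ has norm at most $\sqrt2D$, whence $\|\xi\|_2^2\geq1/(2D^2)$. The claim follows from $1-\cos2\pi t\geq8t^2$ for $|t|\leq\frac12$.
\end{proof}

The next lemma is the argument of Rudin's inequality and Chang's lemma \cite{C02}, stated for entropy.

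\begin{lemma}\label{chang_lemma}
If the characters $\xi_1,\dots,\xi_k$ are dissociated, then $\Ent(t)\geq\frac12\sum_i|\hat\mu(\xi_i)|^{2t}$.
\end{lemma}

\begin{proof}
Let $a_i=\hat\mu(\xi_i)^t$ and $f(\sigma)=\sum_i\operatorname{Re}\left(\overline{a_i}\,e(\ip{\xi_i}{\sigma})\right)$. The mean of $f$ under $\mu^{*t}$ is $\sum|a_i|^2$. Use $e^{ay}\leq\cosh a+y\sinh a$ for $|y|\leq1$, and expand the product. Since the characters are dissociated,
\[
 \E_{\bU}e^f\leq\prod_i\cosh|a_i|\leq\exp\Big(\frac12\sum_i|a_i|^2\Big).
\]
Now apply the variational inequality $\Ent(t)\geq\E_{\mu^{*t}}f-\log\E_{\bU}e^f$.
\end{proof}

The following estimate is adapted from \cite{BHS26}. The chain is not reversible, and its discrete and continuous time versions have different gaps in general \cite{JLP19}. For this reason time is made continuous while the number of steps is kept as part of the state.

\begin{lemma}\label{entropy_lemma}
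Let $0<\epsilon<\frac12$ and $t_0=\max(n,t_{\mix}(1-\epsilon))$. For each integer $j\geq1$, $\Ent(t_0+j)\ll_\epsilon1+t_0/j$.
\end{lemma}

\begin{proof}
Let $N$ be Poisson with mean $\lambda\geq1$ and probabilities $p_k$. For a function $f$ put $d_k=f(k+1)-f(k)$. It is first shown that
\begin{equation}\label{poincare}
 \Var f(N)\ll\lambda\sum_k\min(p_k,p_{k+1})d_k^2.
\end{equation}
Let $k_0=\lceil4\lambda\rceil$. The usual Poincar\'e inequality for the Poisson law bounds the variance of $f(\min(N,k_0))$ by $\lambda\sum_{k<k_0}p_kd_k^2$, and $p_k\leq5p_{k+1}$ in this range. The remainder of $f(N)$ is $\sum_{k\geq k_0}d_k\one(N>k)$. For $k,l\geq k_0$,
\[
 \Prob(N>\max(k,l))\leq\tfrac43\,2^{-|k-l|}\sqrt{p_{k+1}p_{l+1}},
\]
so the remainder has second moment at most $4\sum_{k\geq k_0}p_{k+1}d_k^2$. This proves \eqref{poincare}.

Let $N_x$, $x\in V$, be independent copies of $N$. Let $S=\sum N_x$, and let $X\in\sG$ be the class of the configuration with $N_x$ chips at $x$. Given $S=t$, $X$ has law $\mu^{*t}$. Let $Y$ denote either $S$ or $(X,S)$, so that $Y=\sum N_xa_x$ for elements $a_x$ of an abelian group. Write $p$ for the law of $Y$ and $H_Y(\lambda)$ for its Shannon entropy. Apply \eqref{poincare} in each coordinate by the Efron--Stein inequality, and sum over the fibers of $Y$. Since a sum of minima is at most the minimum of the sums,
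\[
 \Var\log p(Y)\ll\lambda\sum_x\sum_{y:\,p(y)>0}\min(p(y),p(y+a_x))\log^2\frac{p(y)}{p(y+a_x)}.
\]
For $a,b>0$ one has $\frac12\min(a,b)\log^2\frac ab\leq a\log\frac ab-a+b$. Thus
\begin{equation}\label{varentropy}
 \Var\log p(Y)\ll\lambda\sum_x\sum_{y:\,p(y)>0}p(y)\log\frac{p(y)}{p(y+a_x)}=\lambda H_Y'(\lambda).
\end{equation}
The Poisson tails justify differentiation term by term. Also, by Jensen's inequality, $H_S'(\lambda)=n\E\log\frac{S+1}{n\lambda}\leq1/\lambda$.

Let $h=|\sG|\,\mu^{*S}(X)$, and let
\[
 \sK(\lambda)=\E\log h=\E\Ent(S)=\log|\sG|+H_S(\lambda)-H_{(X,S)}(\lambda),
\]
which is non-increasing. The two cases of \eqref{varentropy} give $\Var\log h\ll1-\lambda\sK'(\lambda)$.

A Poisson law with integer mean has its mean as a median. Hence, for $\lambda\geq\lambda_0=t_0/n$,
\[
 \E\min(1,1/h)=1-\E\|\mu^{*S}-\bU\|_{\TV}\geq\epsilon/2.
\]
Since $\min(1,1/h)\log h\leq1$,
\[
 \frac\epsilon2\sK(\lambda)\leq1+\E\left[(\sK(\lambda)-\log h)\min(1,1/h)\right]\leq1+\sd(\log h).
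\]
So there is a constant $C_\epsilon$ such that $-\sK'\geq\sK^2/(C_\epsilon\lambda)$ whenever $\lambda\geq\lambda_0$ and $\sK\geq C_\epsilon$. Integration gives $\sK(\lambda)\leq C_\epsilon\lambda/(\lambda-\lambda_0)$ for $\lambda>\lambda_0$. Finally take $\lambda=(t_0+j)/n$, for which $\Ent(t_0+j)\leq2\sK(\lambda)$ by the property of the median.
\end{proof}

\begin{proof}[Proof of Theorems \ref{cutoff_theorem} and \ref{mixing_theorem}]
Let $t_0$ be as in Lemma \ref{entropy_lemma}, and apply Theorem \ref{spectrum_theorem} with an exponent $\alpha_1$ such that $\frac{\log2}{\log3}<\alpha_1<\alpha$. By Lemmas \ref{chang_lemma} and \ref{entropy_lemma}, for large $n$,
\[
 \sqrt n\left(1-\frac{(\log n)^{\alpha_1}}{D^2n}\right)^{4t_0}\leq\Ent(2t_0)\ll_\epsilon1.
\]
Hence $t_0\geq D^2n(\log n)^{1-\alpha}$ once $n$ is large. This exceeds $n$, so $t_0=t_{\mix}(1-\epsilon)$, and the first estimate of Theorem \ref{mixing_theorem} is proved.

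For the second, let $h_t$ be the density of $\mu^{*t}$ with respect to $\bU$, and let $a=2(1+\Ent(t))/\epsilon$. The mean of $(\log h_t)^+$ under $\mu^{*t}$ is at most $1+\Ent(t)$, so the set $\{h_t>e^a\}$ has $\mu^{*t}$-mass at most $\epsilon/2$. The rest of $\mu^{*t}$ has a density of $L^2(\bU)$ norm at most $e^{a/2}$. By Lemma \ref{gap_lemma} and Parseval's identity, after $t'$ further steps this density is within $\exp(a/2-4t'/(D^2n))$ of its mean in $L^2(\bU)$. Therefore, for all $t$,
\[
 t_{\mix}(\epsilon)\leq t+O_\epsilon\left(D^2n(1+\Ent(t))\right).
\]
Take $t=t_0+\lceil\sqrt{D^2nt_0}\,\rceil$. Since $t_0\geq D^2n$, Lemma \ref{entropy_lemma} gives
\[
 t_{\mix}(\epsilon)\leq t_0+O_\epsilon\left(\sqrt{D^2nt_0}\right).
\]
This proves Theorem \ref{mixing_theorem}. Together, its two estimates give
\[
 1\leq\frac{t_{\mix}(\epsilon)}{t_{\mix}(1-\epsilon)}\leq1+O_\epsilon\left((\log n)^{-(1-\alpha)/2}\right),
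\]
which proves Theorem \ref{cutoff_theorem}.
\end{proof}

\end{document}
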